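\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb CP}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\bep}{\bar\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title[Complete minimal surfaces in the complex projective plane]{On the index of complete minimal surfaces\\ in the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete minimal surface in $\CP^2$ is either a complex curve or has intrinsic diameter at most a universal constant times its Morse index. Thus complete stable minimal surfaces in $\CP^2$ are complex, and those of finite index are complex or compact. Nothing is assumed about orientability, topology, conformal type or area growth. We also classify the complete stable minimal surfaces in $S^2\times S^2$.
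\end{abstract}
\maketitle

\section{Introduction}

Lawson and Simons \cite{LS} proved that a closed stable minimal submanifold of complex projective space is a complex submanifold. For surfaces that are only assumed complete, the model results come from dimension three. If the ambient scalar curvature is uniformly positive, two-sided stable minimal surfaces have bounded radius \cite{SY}. A complete two-sided minimal surface of finite index is therefore compact, and its diameter grows at most linearly with the index (see also Fischer-Colbrie \cite{FC}). We ask whether the Lawson--Simons theorem holds for complete surfaces in $\CP^2$, and whether the index controls the size of those that are not complex.

The classical arguments do not reach these questions. Lawson and Simons use ambient vector fields, which cannot be cut off on a surface of rapid area growth. There is no bound on the radius of a stable ball either, since noncompact complex curves are stable. In $\mathbb R^4$, Micallef \cite{Mi} showed that complete oriented parabolic stable minimal surfaces are holomorphic, and only recently did Li, Wu and Zhou \cite{LWZ} remove parabolicity. They cancel the pole of a meromorphic section against the position vector, viewed as a quaternion. Their theorem concerns index zero in flat space. For curved four-manifolds, the results known to us treat closed surfaces \cite{MW,MU}, or assume that stability persists on covers or that the systole is large \cite{FS,LW}.

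We use the complex structure of the normal bundle to build test sections from holomorphic data on the surface, and we find explicit substitutes on $\CP^2$ for the position vector. The index then bounds the dimension of a space of holomorphic sections, while each stable unit ball carries a definite share of its Bergman density. This gives our main theorem. Throughout, $\CP^2$ has holomorphic sectional curvature $4$, and surfaces are connected and without boundary.

\begin{theorem}\label{thm-main}
There is a universal constant $C$ with the following property. Let $F:\Sigma\to\CP^2$ be a complete minimal immersion of a surface, orientable or not, which is not a complex curve. Then $\Sigma$ contains at most $C\Ind(F)$ pairwise disjoint geodesic balls of radius $1$, so that
\[\diam(\Sigma)\le 2C\Ind(F).\]
In particular:
\begin{enumerate}
\item a complete stable minimal surface in $\CP^2$ is a complex curve;
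\item a complete minimal surface of finite index in $\CP^2$ is a complex curve or is compact.
\end{enumerate}
\end{theorem}

\noindent
The theorem follows from Lemma \ref{lem-dim} and Proposition \ref{prop-mass}. The linear dependence on the index is optimal (Remark \ref{rem-sharp}).

\subsection{Plan of the paper}
Section 2 sets up the second variation and proves the identities that we need. Section 3 proves Theorem \ref{thm-main} for oriented surfaces. Section 4 removes orientability, bounds the degree of a closed surface by its index, and treats $S^2\times S^2$.

\section{Minimal surfaces in $\CP^2$}

In Sections 2 and 3 the surface $\Sigma$ is oriented. We write $\ep=(e_1-ie_2)/\sqrt2$ for a local unit vector of type $(1,0)$ on $\Sigma$. Hermitian products $\<\cdot,\cdot\>$ are linear in the first entry, $\|\cdot\|$ is the $L^2$ norm, and $\Gamma_c$ denotes smooth compactly supported sections. Pullbacks by $F$ are left implicit, and $C$ denotes universal constants.

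\subsection{The second variation and the Morse index}
Let $Q$ be half the Hermitian extension of the second variation of area. It is defined on the space $\mathcal S$ of compactly supported Lipschitz sections of the complexified normal bundle. In its standard complex form \cite{Mi,MW} it reads
\begin{equation}\label{eq-Q}
Q(s)=Q(s,s)=\int_\Sigma|\nabla^\perp_{\bep}s|^2-|(\nabla_\ep s)^\top|^2-\<\mathcal R(s\wedge\ep),s\wedge\ep\>,
\end{equation}
where $\mathcal R$ is the ambient curvature operator. We have $Q(\bar s)=Q(s)$. The \emph{Morse index} $\Ind(F)$ is the supremum of the complex dimensions of subspaces on which $Q$ is negative definite. An open set is \emph{stable} if $Q\ge0$ on the sections supported in it.

The next lemma is a standard fact about indefinite inner product spaces.

\begin{lemma}\label{lem-Z}
If $\Ind(F)=m<\infty$ and $\Omega$ is stable, there is a subspace $Z\subset\mathcal S$ of codimension $m$ on which $Q\ge0$ and which contains every section supported in $\Omega$.
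\end{lemma}

\begin{proof}
Take a $Q$-orthogonal splitting $\mathcal S=\mathcal S_-\oplus\mathcal S_+$, with $\mathcal S_-$ negative definite of dimension $m$ and $Q\ge0$ on $\mathcal S_+$. If $s$ is supported in $\Omega$, then $-Q(s_-)\le Q(s_+)$. So $s_+\mapsto s_-$ is a well-defined contraction from a subspace of $(\mathcal S_+,Q)$ to $(\mathcal S_-,-Q)$. Extend it to a contraction $T$ on $\mathcal S_+$, using orthogonal projection in the Hilbert completion, and let $Z$ be the graph of $T$.
\end{proof}

\subsection{Splitting the normal bundle}
Represent points of $\CP^2$ by unit vectors $x=(x_0,x_1,x_2)$. The $x_\alpha$ are sections of the hyperplane bundle $H$, and covariant derivatives are computed along horizontal lifts. Let $E=x^\perp\subset\C^3$, with the projected connection, and let $G=H\oplus H^{-2}$. The formula $j\zeta=\bar x\times\bar\zeta$ defines parallel antilinear isometries $E\otimes H^k\to E\otimes H^{-1-k}$ with $j^2=-1$ and $j\zeta\perp\zeta$.

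A real tangent vector is an element $\zeta\in E\otimes H$. The map $\zeta\mapsto(\zeta,j\zeta)/\sqrt2$ extends to a parallel unitary isomorphism
\[T\CP^2\otimes\C=E\otimes G.\]
Under it, the complex bilinear metric is the product of the determinant forms of $E$ and $G$. Null vectors are therefore decomposable, and we can write
\[\ep=\sigma\otimes\tau,\qquad \bep=\nu\otimes\tau^\perp,\qquad \nu=j\sigma,\quad \tau=(\tau_1,\tau_2),\quad\tau^\perp=(-\bar\tau_2,\bar\tau_1),\]
with $|\sigma|=|\tau|=1$. Then $(x,\sigma,\nu)$ is a special unitary frame, and
\begin{equation}\label{eq-dx}
\begin{aligned}
\nabla_\ep x&=\sqrt2\,\tau_1\sigma, &\nabla_\ep\bar x&=-\sqrt2\,\tau_2\bar\nu,\\
\nabla_{\bep}x&=-\sqrt2\,\bar\tau_2\nu,\qquad &\nabla_{\bep}\bar x&=\sqrt2\,\bar\tau_1\bar\sigma.
\end{aligned}
\end{equation}
Put $p=|\tau_1|^2$ and $q=|\tau_2|^2$, so that $p+q=1$.

Every bundle over $\Sigma$ carries the holomorphic structure defined by its connection, and $|\db v|=|\nabla_{\bep}v|$. The minimal surface equation $\nabla_{\bar z}F_z=0$ implies that $\ell_E=\C\sigma$ and $\ell_G=\C\tau$ are holomorphic subbundles. In particular the projections of $\ell_G$ to $H$ and $H^{-2}$ are holomorphic. Hence $pq>0$ off a discrete set, unless $p\equiv0$ or $q\equiv0$, in which case $F$ is a complex curve.

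Give $A=\ell_E^\perp$ and $B=\ell_G^\perp$ the projected connections. Both are preserved by $\nabla_\ep$. The eigenbundles of the complex structure of the normal bundle are
\[N_1=A\otimes\ell_G,\qquad N_2=\ell_E\otimes B=\overline{N_1}.\]
The curvature operator of $\CP^2$ equals $2$ on $\Lambda^-$, equals $6$ on the K\"ahler form, and vanishes on $\Lambda^{2,0}\oplus\Lambda^{0,2}$. For $s\in N_2$ the bivector $s\wedge\ep$ is anti-self-dual. For $s\in N_1$ it is self-dual and proportional to $\tau\otimes\tau$, whose K\"ahler component has square norm $2pq$. Thus the last term of \eqref{eq-Q} is $\kappa|s|^2$, where
\begin{equation}\label{eq-kappa}
\kappa=12pq\ \text{ on }N_1,\qquad\kappa=2\ \text{ on }N_2.
\end{equation}

We also need the twisted bundles $A'=A\otimes H^{-1}$ and $B'=B\otimes H$. The metric identifies $A\otimes B=A'\otimes B'=\C\bep$ with the canonical bundle of $\Sigma$. So for sections $u$ of $A$ and $v$ of $B$, the product $uv$ is a $(1,0)$-form, and we write $d(uv)=(\db u)v+u\,\db v$. Integration makes $L^2(A)$ dual to $L^2(\Lambda^{0,1}\otimes B)$, and $L^2(B)$ dual to $L^2(\Lambda^{0,1}\otimes A)$. The same holds for $A'$ and $B'$.

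\subsection{A sum formula}
Let $V$ be $E$ or $G$, possibly tensored with a power of $H$. Let $(\xi,\xi^\perp)$ be the corresponding frame $(\sigma,\nu)$ or $(\tau,\tau^\perp)$, and let $\pi$ be the projection onto $\C\xi$. For a section $\psi$ of $V$ set $\theta(\psi)=\<\nabla_{\bep}\psi,\xi\>$. We call a finite family $\{\psi\}$ \emph{balanced with weight $\omega$} if at each point the three vectors
\[(\<\psi,\xi\>)_\psi,\qquad(\<\psi,\xi^\perp\>)_\psi,\qquad(\theta(\psi))_\psi\]
are mutually orthogonal and the first two have square norm $\omega$.

For $V=E,\ E\otimes H^{-1},\ G,\ G\otimes H$, let $v$ be a section of $B,\ B',\ A,\ A'$ respectively. Then the tensor product $v\,\pi\psi$ is a normal section. The following formula is a curved version of \cite[Lemma 3.1]{LWZ}, which in turn refines Micallef's averaging argument \cite{Mi}.

\begin{lemma}\label{lem-sum}
For a balanced family with weight $\omega$ and compactly supported $v$,
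\begin{equation}\label{eq-sum}
\sum_\psi Q(v\,\pi\psi)=\int_\Sigma\omega|\db v|^2-\gamma|v|^2,\qquad\text{where }\ \gamma=\kappa\omega-\sum_\psi|\theta(\psi)|^2.
\end{equation}
The identity holds pointwise for the integrands in \eqref{eq-Q}.
\end{lemma}

\begin{proof}
Put $c=\<\nabla_\ep\xi,\xi^\perp\>$. Then $\<\nabla_{\bep}\xi^\perp,\xi\>=-\bar c$, so
\begin{equation}\label{eq-dbar}
\nabla^\perp_{\bep}(v\,\pi\psi)=\big(\<\psi,\xi\>\nabla_{\bep}v+\bar c\,\<\psi,\xi^\perp\>v+\theta(\psi)v\big)\,\xi.
\end{equation}
Since $\nabla_\ep$ preserves $A$ and $B$, the tangential part of $\nabla_\ep(v\,\pi\psi)$ has norm $|c|\,|v|\,|\<\psi,\xi\>|$. On summing over the family, the cross terms in the square of \eqref{eq-dbar} vanish and the two terms $\omega|c|^2|v|^2$ cancel.
\end{proof}

\subsection{Balanced families}
Given $y\in\CP^2$, choose a special unitary basis $\mathbf e_0,\mathbf e_1,\mathbf e_2$ of $\C^3$ with $y=[\mathbf e_0]$. Greek indices run over $0,1,2$, and $i,k$ run over $1,2$. Define
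\begin{gather*}
w=w_y=1-|x_0|^2=\sin^2\operatorname{dist}(\cdot,y),\qquad\psi_\alpha=\mathbf e_\alpha-\bar x_\alpha x\in\Gamma(E),\\
\chi_1=(x_1,-\bar x_0\bar x_2),\qquad\chi_2=(x_2,\bar x_0\bar x_1)\in\Gamma(G).
\end{gather*}

\begin{lemma}\label{lem-fam}
The following families are balanced, with $\omega$ and $\gamma$ as listed.
\[
\begin{array}{cllcc}
&\text{family}&v\text{ in}&\omega&\gamma\\ \hline
\mathrm{(a)}&\psi_\alpha&B&1&2\\
\mathrm{(a')}&j\psi_\alpha&B'&1&2\\
\mathrm{(b)}&\psi_0,\ x_\alpha\,j\psi_0&B&w&\ge2pw\\
\mathrm{(b')}&j\psi_0,\ \bar x_\alpha\psi_0&B'&w&\ge2qw\\
\mathrm{(c)}&(x_\alpha,0),\ (0,\bar x_\alpha\bar x_\beta)&A&1&6pq\\
\mathrm{(c')}&(x_\alpha x_\beta,0),\ (0,\bar x_\alpha)&A'&1&6pq\\
\mathrm{(d)}&\chi_1,\ \chi_2,\ (0,\bar x_i\bar x_k)&A&w&\ge4pqw
\end{array}
\]
\end{lemma}

\begin{proof}
We have $\nabla\psi_\alpha=-\bar x_\alpha\nabla x$. By \eqref{eq-dx}, both $\nabla_{\bep}\psi_\alpha$ and $\nabla_{\bep}j\psi_\alpha=j\nabla_\ep\psi_\alpha$ are multiples of $\nu$. So $\theta(\psi_\alpha)=\theta(j\psi_\alpha)=0$, which gives (a) and (a$'$).

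The sections $\psi_0$ and $j\psi_0$ are orthogonal, each of square norm $w$. Also $\theta(x_\alpha j\psi_0)=\<j\psi_0,\sigma\>\nabla_{\bep}x_\alpha$. Now $\sum\bar x_\alpha\nabla x_\alpha=0$ and $|\nabla_{\bep}x|^2=2q$ give (b). Case (b$'$) is the same, with $|\nabla_{\bep}\bar x|^2=2p$.

Put $\lambda=\sqrt2\,\bar\tau_1\bar\tau_2$, so that $|\lambda|^2=2pq$. Then
\[\theta(x_\alpha,0)=-\lambda\nu_\alpha,\qquad\theta(0,\bar x_\alpha\bar x_\beta)=\lambda(\bar\sigma_\alpha\bar x_\beta+\bar x_\alpha\bar\sigma_\beta).\]
Since $x$ is orthogonal to $\sigma$ and $\nu$, family (c) is balanced with $\sum|\theta|^2=6pq$. Case (c$'$) is the same.

The conditions on the weight in (d) follow from $\sum|x_i|^2=w=(1-w)w+w^2$ and from $x_1(-x_0x_2)+x_2(x_0x_1)=0$. Using $\nu=\bar x\times\bar\sigma$ we find
\[\theta(\chi_1)=-2\lambda\bar\sigma_0\bar x_2,\qquad\theta(\chi_2)=2\lambda\bar\sigma_0\bar x_1.\]
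Hence the sum of $\theta(\chi)\bar\chi$ over the family is $(0,2\lambda w\<x,\sigma\>)=0$, and the family is balanced. Finally $\sum|\theta|^2=4pq(w+|\sigma_0|^2)\le8pqw$.
\end{proof}

\subsection{A bilinear identity}
Consider the following six pairs $(\chi,\psi)$ of sections of $G$ and $E$:
\begin{equation}\label{eq-pairs}
(\chi_1,\psi_1),\quad(\chi_2,\psi_2),\quad\big((x_0,0),\psi_0\big),\quad\big((0,\bar x_0\bar x_\alpha),x_\alpha j\psi_0\big).
\end{equation}
Since $\sum x_\alpha\psi_\alpha=0$ and $j\psi_0=\bar x_2\psi_1-\bar x_1\psi_2$, they satisfy
\begin{equation}\label{eq-rel}
\sum\psi\otimes\chi=0.
\end{equation}
This relation lets us recover $\db$ from the second variation.

\begin{lemma}\label{lem-bil}
For $u\in\Gamma_c(A)$ and $v\in\Gamma_c(B)$, with the sum taken over \eqref{eq-pairs},
\[\sqrt2\,\Big|\int_\Sigma(1-qw)\,u\,\db v\Big|\le\Big|\sum Q(v\,\pi\psi,\overline{u\,\pi\chi})\Big|+C\int_\Sigma\sqrt w\,|u||v|.\]
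\end{lemma}

\begin{proof}
Write $t=v\,\pi\psi$ and $s=u\,\pi\chi$, and denote the complex bilinear metric by a dot. Both $t$ and $\bar s$ lie in $N_2$. Polarizing \eqref{eq-Q} gives, with $c=\<\nabla_\ep\sigma,\nu\>$,
\[Q(t,\bar s)=\int_\Sigma\nabla^\perp_{\bep}t\cdot\nabla^\perp_\ep s-(|c|^2+2)\,t\cdot s.\]
Here $\nabla_{\bep}^\perp t$ is given by \eqref{eq-dbar}, and $\nabla^\perp_\ep s=(\<\chi,\tau\>\nabla_\ep u+\<\nabla_\ep\chi,\tau\>u)\,\tau$. By \eqref{eq-rel}, all terms in which neither $\psi$ nor $\chi$ is differentiated sum to zero. Moreover $\sum\<\chi,\tau\>\theta(\psi)=0$, because $\sum\bar x_\alpha\nabla x_\alpha=0$.

Next, the two components of $\sum\psi\otimes\nabla_\ep\chi$ are $\sum\psi_\alpha\nabla_\ep x_\alpha=\sqrt2\,\tau_1\sigma$ and
\[-\bar x_0(\psi_1\nabla_\ep\bar x_2-\psi_2\nabla_\ep\bar x_1)=\sqrt2\,\tau_2\bar x_0\,\mathrm{pr}_E(\bar\nu\times\mathbf e_0)=\sqrt2\,\tau_2(1-w)\sigma.\]
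The last step uses $\mathbf e_0=x_0\bar x+\sigma_0\bar\sigma+\nu_0\bar\nu$. Therefore
\[\sum\<\nabla_\ep\chi,\tau\>\psi=\sqrt2\,(1-qw)\,\sigma.\]
This has no $\nu$-component, so $c$ drops out completely. Two terms remain. The first is $\sqrt2\int(1-qw)u\,\db v$, up to a constant factor of modulus one. The integrand of the second has modulus $|\sum\<\nabla_\ep\chi,\tau\>\theta(\psi)|\,|u||v|$, and $|\theta(\psi)|\le C\sqrt w$.
\end{proof}

\section{Complete minimal surfaces of finite index}

In this section $F$ is complete and not a complex curve, and $m=\Ind(F)<\infty$. Fix a stable open set $\Omega\subset\Sigma$, not necessarily connected, and a subspace $Z$ as in Lemma \ref{lem-Z}. We abbreviate $\|u\|_1=\|u\|+\|\db u\|$.

\subsection{A finite-dimensional space of holomorphic sections}
Let $\mathcal E\subset\Gamma(E)$ be spanned by the sections $x_\alpha\bar x_\beta\psi_\mu$ and $x_\alpha j\psi_\beta$. It has dimension at most $36$ and does not depend on the choice of basis. Set
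\begin{align*}
\mathcal B&=\{v\in\Gamma_c(B):v\,\pi\psi\in Z\text{ for all }\psi\in\mathcal E\},\\
\mathcal B'&=\{v\in\Gamma_c(B'):v\,\pi\psi\in Z\text{ for all }\psi\in j\mathcal E\}.
\end{align*}
These spaces have codimension at most $36m$ and contain all sections supported in $\Omega$. Families (a) and (a$'$) give
\begin{equation}\label{eq-gap}
\|\db v\|^2\ge2\|v\|^2\qquad\text{for $v\in\mathcal B$ and for $v\in\mathcal B'$.}
\end{equation}

For $u\in L^2(A)$ and $g\in L^2(\Lambda^{0,1}\otimes A)$, we write $Du=g$ if
\[\int_\Sigma u\,\db v+gv=0\qquad\text{for all }v\in\mathcal B.\]
This implies $\db u=g$ on $\Omega$, so $u$ is smooth on $\Omega$ when $g$ is. By \eqref{eq-gap} and the Riesz theorem, as in H\"ormander's method \cite{Ho}, the equation $Du=g$ always has a solution with $\|u\|\le\|g\|$. Let $W=\{u:Du=0\}$, and define $W'\subset L^2(A')$ in the same way from $\mathcal B'$.

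\begin{lemma}\label{lem-dim}
The spaces of $L^2$ holomorphic sections of $A$ and of $A'$ over $\Sigma$ each have dimension at most $9m$. Consequently $\dim W\le45m$ and $\dim W'\le45m$.
\end{lemma}

\begin{proof}
Suppose $U$ is a space of $L^2$ holomorphic sections of $A$ of dimension $9m+1$. By completeness there are compactly supported cutoffs $\phi\to1$ with $\sup|\nabla\phi|\to0$. For family (c) and $u\in U$,
\[\sum_\chi Q(\phi u\,\pi\chi)=\int_\Sigma|\db\phi|^2|u|^2-6pq\,\phi^2|u|^2.\]
Since $pq>0$ almost everywhere and $\dim U<\infty$, one choice of $\phi$ makes this negative for all nonzero $u\in U$. But family (c) has only nine distinct members, so for some $u\ne0$ all the sections $\phi u\,\pi\chi$ lie in $Z$. This is a contradiction.

Each $u\in W$ defines a functional $v\mapsto\int u\,\db v$ on $\Gamma_c(B)/\mathcal B$, which vanishes only if $u$ is holomorphic. Hence $\dim W\le9m+36m$. For $A'$ and $W'$ use family (c$'$).
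\end{proof}

Let $K=\sum|h|^2$, where $h$ runs over an orthonormal basis of $W$ and one of $W'$. This \emph{Bergman density} satisfies
\begin{equation}\label{eq-K}
\int_\Omega K\le90m,\qquad|h|\le\sqrt K\,\|h\|\ \text{ on $\Omega$, for $h\in W$ or $h\in W'$.}
\end{equation}
The rest of the section bounds $K$ from below.

\subsection{Test sections with a pole}
Fix $a\in\Omega$ and take $y=F(a)$. Let $z$ be a holomorphic coordinate centered at $a$. Choose local holomorphic frames $b$ of $B$ and $b'$ of $B'$ with $b'=x_0b$ at $a$. Let $\phi$ be a cutoff equal to $1$ near $a$ and supported in a small disc in $\Omega$. Put
\[\mathcal T=(\mathcal B\oplus\mathcal B')+\C\,(\phi b/z,\ \phi b'/z).\]
For $(v,v')\in\mathcal T$ we compute $\db v$ and $\db v'$ on $\Sigma\setminus\{a\}$.

As in \cite{LWZ}, we cancel the pole with families that vanish at $y$. Family (b) gives no control where $p$ is small, and family (b$'$) gives none where $q$ is small. This is why we use two sections with matching poles.

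\begin{lemma}\label{lem-pole}
For $(v,v')\in\mathcal T$ we have $\|\sqrt w\,v\|\le C(\|\db v\|+\|\db v'\|)$.
\end{lemma}

\begin{proof}
If a smooth section $\beta$ has $\beta(a)=0$ and $\db\beta(a)=0$, then $\beta/z$ is Lipschitz. By \eqref{eq-dbar} this applies to $\pi\psi$ for $\psi$ in families (b) and (b$'$). It also applies to $wb$, $wb'$, $b-\bar x_0b'$ and $b'-x_0b$, since $\nabla x_0=0$ at $y$. So all test sections used below are Lipschitz. Their pole parts are supported in $\Omega$, and they lie in $Z$ by the definition of $\mathcal E$. Thus \eqref{eq-sum} applies to them and is nonnegative.

Put $X=\|\sqrt w\,v\|$, $X'=\|\sqrt w\,v'\|$ and $\delta=\|\db v\|+\|\db v'\|$. Families (b) and (b$'$) give $\|\sqrt{pw}\,v\|\le\delta$ and $\|\sqrt{qw}\,v'\|\le\delta$. Since $p+q=1$,
\begin{equation}\label{eq-p1}
\int_\Sigma w|v||v'|\le\delta(X+X').
\end{equation}
By \eqref{eq-dx} we have $|\db\bar x_0|^2\le2w$ and $|\db w|^2\le2w(1-w)$. Applying family (a) to $v-\bar x_0v'$ therefore gives
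\begin{equation}\label{eq-p2}
\|v-\bar x_0v'\|\le X'+\delta.
\end{equation}
Applying it to $wv$ gives $\|wv\|\le(X^2-\|wv\|^2)^{1/2}+\delta$, and hence
\begin{equation}\label{eq-p3}
\|wv\|\le X/\sqrt2+\delta.
\end{equation}
Now $|v|\le|v-\bar x_0v'|+|v'|$, so \eqref{eq-p1}--\eqref{eq-p3} yield
\[X^2\le(X/\sqrt2+\delta)(X'+\delta)+\delta(X+X').\]
Applying family (a$'$) to $v'-x_0v$ and $wv'$ gives the same inequality with $X$ and $X'$ exchanged. Adding the two, we obtain
\[(1-1/\sqrt2)(X^2+X'^2)\le4\delta(X+X')+2\delta^2,\]
and so $X\le C\delta$.
\end{proof}

By duality, solving $\db$ almost commutes with ambient functions wherever $K$ is small.

\begin{lemma}\label{lem-comm}
Let $u\in\Gamma_c(A)$ be supported in $\Omega$ and let $f\in C^\infty(\CP^2)$. There is a smooth section $u_f$ of $A$ over $\Omega$ with
\[\db u_f=f\,\db u,\qquad|u_f-fu|\le C\sqrt K\,\|f\|_{C^1}\|u\|_1\quad\text{on }\Omega.\]
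\end{lemma}

\begin{proof}
We may assume $\|f\|_{C^1}=\|u\|_1=1$. Solve $Du_f=f\,\db u$ with $\|u_f\|\le1$. Fix $a\in\Omega$, put $y=F(a)$, and let $g=(f-f(y))\,\db u$. Since $|f-f(y)|\le C\sqrt w$, Lemma \ref{lem-pole} gives $|\int gv|\le C(\|\db v\|+\|\db v'\|)$ on $\mathcal T$. By the Riesz theorem there are $e\in L^2(A)$ and $e'\in L^2(A')$, of norm at most $C$, such that
\[\int_\Sigma e\,\db v+e'\,\db v'+gv=0\qquad\text{for all }(v,v')\in\mathcal T.\]
Testing with $\mathcal B\oplus\mathcal B'$ shows that $De=g$ and $e'\in W'$. Testing with $(\phi b/z,\phi b'/z)$ and using Stokes' theorem shows that $eb+e'b'=0$ at $a$. Hence $|e(a)|=|e'(a)|\le C\sqrt{K(a)}$.

The section $u_f-f(y)u-e$ lies in $W$ and has norm at most $C$, so its value at $a$ is also at most $C\sqrt{K(a)}$. This proves the estimate at $a$. The section $u_f$ does not depend on $a$.
\end{proof}

\subsection{A Poincar\'e inequality}
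We next estimate sections that are concentrated over a small ball of $\CP^2$. The closure of $\db\mathcal B$ in $L^2(\Lambda^{0,1}\otimes B)$ is the annihilator $W^\circ$ of $W$.

\begin{lemma}\label{lem-hardy}
Let $y\in\CP^2$, let $u\in\Gamma_c(A)$ be supported in $\Omega$, and let $k\in W^\circ$. Then
\[\Big|\int_\Sigma uk\Big|\le C\big(\|\sqrt w\,u\|+\|\sqrt w\,\db u\|\big)\|k\|+C\|\db u\|\,\|\sqrt w\,k\|.\]
\end{lemma}

\begin{proof}
By density we may take $k=\db v$ with $v\in\mathcal B$, and then $\|v\|\le\|k\|$. All sections in Lemma \ref{lem-bil} lie in $Z$, where $Q$ satisfies the Cauchy--Schwarz inequality. Also, $Q$ of each section is at most the sum of $Q$ over its family.

The first two pairs in \eqref{eq-pairs} come from families (d) and (a), so each contributes at most $\|\sqrt w\,\db u\|\,\|k\|$. The other four come from (c) and (b), so each contributes at most $\|\db u\|\,\|\sqrt w\,k\|$. The terms $\int qw\,uk$ and $\int\sqrt w\,|u||v|$ are bounded by $\|\sqrt w\,u\|\,\|k\|$.
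\end{proof}

Let $D_r$ be the geodesic ball of radius $r$ about a fixed point of $\Sigma$. Assume $D_1\subset\Omega$ and put $M(r)=\int_{D_r}K$.

\begin{lemma}\label{lem-poin}
If $0<s<r\le1$ and $u$ is a smooth section of $A$ or $A'$ with compact support in $D_{r-s}$, then
\[\|u\|\le C\big(M(r)/s^2\big)^{1/8}\|u\|_1.\]
\end{lemma}

\begin{proof}
The case of $A'$ follows from that of $A$, applied to the sections $x_\alpha u$. So let $u$ be a section of $A$ with $\|u\|_1=1$. Put $\eta=\sqrt{M(r)}/s$. We may assume $\eta\le1$.

For $0<\rho\le1$ choose at most $C\rho^{-4}$ smooth real functions $f$ on $\CP^2$ with $\sum f^2=1$. We require that $\|f\|_{C^1}\le C/\rho$ and that each $f$ be supported in some set $\{w_y\le\rho^2\}$. Fix one such $f$, with its weight $w=w_y$, and put $n_f=\|fu\|+\|f\,\db u\|\le1$.

Let $\phi$ be a cutoff supported in $D_r$, equal to $1$ on $D_{r-s}$, with $|\nabla\phi|\le C/s$. Put $\hat u=\phi u_f$. Then $\hat u-fu=\phi(u_f-fu)$ and $\db\hat u-f\,\db u=(\db\phi)(u_f-fu)$. By Lemma \ref{lem-comm},
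\[\|\hat u-fu\|+\|\db\hat u-f\,\db u\|\le C\eta/\rho.\]
Consequently
\begin{equation}\label{eq-hat}
\|\hat u\|_1\le n_f+C\eta/\rho,\qquad\|\sqrt w\,\hat u\|+\|\sqrt w\,\db\hat u\|\le\rho\,n_f+C\eta/\rho.
\end{equation}

Choose $k$ with $\|k\|\le1$, vanishing wherever $fu$ does, such that $\int fu\,k=\|fu\|$. Split it orthogonally as $k=k_1+k_2$ with $k_1\in W^\circ$. Since $k$ is supported in $D_r$, \eqref{eq-K} gives
\[\|k_2\|=\sup\Big\{\Big|\int hk\Big|:h\in W,\ \|h\|\le1\Big\}\le\sqrt{M(r)}\le\eta.\]
Thus $\|k_1\|\le1$ and $\|\sqrt w\,k_1\|\le\rho+\eta$. Lemma \ref{lem-hardy} and \eqref{eq-hat} now give
\[\|fu\|\le C\eta/\rho+\eta\|\hat u\|+\Big|\int\hat u\,k_1\Big|\le C(\rho\,n_f+\eta/\rho).\]
Square and sum over $f$. Since $\sum n_f^2\le2$, we get $\|u\|\le C(\rho+\eta\rho^{-3})$. Take $\rho=\eta^{1/4}$, or let $\rho\to0$ if $\eta=0$.
\end{proof}

\subsection{The index estimate}
An iteration of De Giorgi type turns this inequality into a lower bound for $K$.

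\begin{proposition}\label{prop-mass}
There is a universal $\delta_0>0$ such that $\int_{D_1}K>\delta_0$ for every geodesic unit ball $D_1\subset\Omega$.
\end{proposition}

\begin{proof}
Let $0<2s<r\le1$. Take a cutoff $\phi$ supported in $D_{r-s}$, equal to $1$ on $D_{r-2s}$, with $|\nabla\phi|\le C/s$. Elements $h$ of $W$ and $W'$ are holomorphic on $\Omega$, so $\|\phi h\|_1^2\le Cs^{-2}\int_{D_r}|h|^2$. Apply Lemma \ref{lem-poin} to $\phi h$ and sum over orthonormal bases. This gives
\[M(r-2s)\le Cs^{-5/2}M(r)^{5/4}.\]
For $M_n=M(\frac12+2^{-n-1})$ we obtain $M_{n+1}\le C_12^{5n/2}M_n^{5/4}$, with $C_1$ universal. Put $\delta_0=(2^{10}C_1)^{-4}$.

If $M_0\le\delta_0$, induction gives $M_n\le2^{-10n}\delta_0$, so $M(1/2)=0$. Lemma \ref{lem-poin} then says that every smooth section of $A$ supported in $D_{1/4}$ vanishes, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} for oriented $\Sigma$]
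We may assume $m=\Ind(F)<\infty$. Take $n$ pairwise disjoint unit balls. Sections with disjoint supports are $Q$-orthogonal. So at most $m$ of the balls are unstable, and the union $\Omega$ of the others is stable. For this $\Omega$, Proposition \ref{prop-mass} and \eqref{eq-K} give $(n-m)\delta_0\le90m$. Thus $n\le Cm$ with $C=1+90/\delta_0$.

Taking $n=1$ shows that $m\ge1$, which is (1). A minimizing geodesic of length $L$ passes through the centers of $\lfloor L/2\rfloor+1$ disjoint unit balls. Hence $\diam(\Sigma)\le2Cm$, and (2) follows from the Hopf--Rinow theorem.
\end{proof}

\begin{remark}\label{rem-sharp}
The Clifford torus in $\CP^2$ is flat, minimal and Lagrangian, and its Jacobi operator has constant coefficients in a parallel normal frame. Unwrap it $k$ times in a fixed direction. The resulting torus has diameter at least $ck$ for some $c>0$, and counting Fourier modes shows that its index is at most $Ck$. So no bound sublinear in the index is possible.
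\end{remark}

\section{Remarks on nonorientable surfaces, closed surfaces and $S^2\times S^2$}

\subsection{The nonorientable case}\label{sec-non}
We complete the proof of Theorem \ref{thm-main}. Let $\Sigma$ be nonorientable, with orientation cover $\tilde\Sigma$ and deck involution $\iota$. Since $\iota$ exchanges $\C\ep$ and $\C\bep$, it exchanges $\ell_E$ with $A$, $\ell_G$ with $B$, $N_1$ with $N_2$, and $p$ with $q$. In particular $\tilde\Sigma$ is not a complex curve.

For a normal section $s$ on $\tilde\Sigma$, the section $s+\iota^*s$ descends to $\Sigma$. The index form of $\Sigma$ pulls back under this map to
\[\hat Q(s,t)=Q(s,t)+Q(s,\iota^*t).\]
The form $\hat Q$ has index $\Ind(F)$, and it is nonnegative on sections supported over a stable subset of $\Sigma$.

We claim that Lemmas \ref{lem-sum} and \ref{lem-bil} hold for $\hat Q$. The bundles $N_1$ and $N_2$ are parallel and orthogonal, so $Q$ pairs them by a term of order zero. Also $\iota^*(v\,\pi\psi)=(\iota^*v)(1-\pi)\psi$ for an ambient section $\psi$. In Lemma \ref{lem-sum} the extra integrand is therefore a multiple of $\sum\<\psi,\xi\>\overline{\<\psi,\xi^\perp\>}$, which vanishes for a balanced family. In Lemma \ref{lem-bil} it is linear in $\sum\psi\otimes\chi$, which vanishes by \eqref{eq-rel}. This proves the claim.

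So Section 3 applies on $\tilde\Sigma$ with $\hat Q$ in place of $Q$. Given $n$ disjoint unit balls in $\Sigma$, take for $\Omega$ the preimage of the union of the stable ones. It contains at least $n-m$ disjoint unit balls, and we conclude as before. \qed

\subsection{The degree of a closed minimal surface}
The same test sections give a topological bound in which the genus does not appear.

\begin{proposition}
Let $F:\Sigma\to\CP^2$ be a closed oriented minimal surface which is not a complex curve, with degree $d$ and normal Euler number $e$. Then $18\Ind(F)\ge|e|+|d|$. If $F$ is an embedding, then $18\Ind(F)\ge d^2+|d|$.
\end{proposition}

\begin{proof}
Since $\ell_G\otimes B=H^{-1}$, we have $N_1=A\otimes B^{-1}\otimes H^{-1}$. As $A\otimes B$ is canonical, the Riemann--Roch theorem gives
\[h^0(A)-h^0(B)=\tfrac12(\deg N_1+d),\qquad h^0(A')-h^0(B')=\tfrac12(\deg N_1-d).\]
By Lemma \ref{lem-dim}, $h^0(A)$ and $h^0(A')$ are at most $9\Ind(F)$. The same argument with families (a) and (a$'$) bounds $h^0(B)$ and $h^0(B')$ by $3\Ind(F)$. Finally $|\deg N_1|=|e|$, and $|e|=d^2$ for an embedding.
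\end{proof}

\subsection{Stable surfaces in $S^2\times S^2$}
Give both factors curvature $4$. Torralbo and Urbano \cite{TU} showed that a closed stable minimal surface in $S^2\times S^2$ is complex for one of the two product complex structures $(J,\pm J)$. Here too compactness is unnecessary.

\begin{theorem}
A complete stable minimal surface in $S^2\times S^2$ is a complex curve for $(J,J)$ or for $(J,-J)$.
\end{theorem}

\begin{proof}
Once a suitable balanced family is found, the argument follows \cite{LWZ}. Represent points by unit vectors $x,y\in\C^2$, whose coordinates are sections of the hyperplane bundles $H_1,H_2$. Put $x^\perp=(-\bar x_1,\bar x_0)$, and likewise for $y$. Record a complex tangent vector by the coefficients $(\alpha,\beta,\alpha',\beta')$ in
\[\nabla x=\alpha x^\perp,\quad\nabla y=\beta y^\perp,\quad\nabla\bar x=\alpha'\,\overline{x^\perp},\quad\nabla\bar y=\beta'\,\overline{y^\perp}.\]
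Let $E=H_1H_2^{-1}\oplus H_1^{-1}H_2$ and $G=H_1H_2\oplus H_1^{-1}H_2^{-1}$. The map
\[\sigma\otimes\tau\mapsto\sqrt2\,(\sigma_1\tau_1,\ \sigma_2\tau_1,\ \sigma_2\tau_2,\ -\sigma_1\tau_2)\]
identifies $E\otimes G$ with the complexified tangent bundle. Assume first that $\Sigma$ is oriented, and define $A,B,p,q,\lambda$ as before. Then Lemma \ref{lem-sum} holds, with $\kappa=8pq$ on $N_1$. The surface is complex for $(J,J)$ if $pq\equiv0$, and for $(J,-J)$ if $\sigma_1\sigma_2\equiv0$.

Consider the following sections of $G$ and their values of $\theta$:
\[
\begin{array}{ll}
(x_1y_0,\,-\bar x_0\bar y_1),&\theta=2\lambda\,\bar\sigma_1x_1\bar y_1,\\
(x_0y_1,\,\bar x_1\bar y_0),&\theta=-2\lambda\,\bar\sigma_2\bar x_1y_1,\\
\sqrt2\,(x_1y_1,\,0),&\theta=\sqrt2\,\lambda\,(\bar\sigma_2\bar x_0y_1-\bar\sigma_1x_1\bar y_0),\\
\sqrt2\,(0,\,\bar x_1\bar y_1),\qquad&\theta=\sqrt2\,\lambda\,(\bar\sigma_1x_0\bar y_1+\bar\sigma_2\bar x_1y_0).
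\end{array}
\]
From these formulas, the family is balanced with weight $w=|x_1|^2+|y_1|^2$, and $\sum|\theta|^2=4pqw$. So $\gamma=4pqw$. The weight vanishes at a single point, which we may choose freely. The families at a point and at its antipode together have constant weight. The isometry $y\mapsto\bar y$ exchanges $E$ and $G$, so stability gives
\[\|\db v\|^2\ge4\int_\Sigma|\sigma_1\sigma_2|^2|v|^2\qquad\text{for }v\in\Gamma_c(B).\]

Suppose $\sigma_1\sigma_2\ne0$ at some point $a$. By duality, $\db e=g$ has a solution $e\in L^2(A)$ for every smooth $g$ supported near $a$. Take $g=(\db\phi)\,b/z$, where $b$ is a local holomorphic frame of $A$ and $\phi,z$ are as in Section 3.2. Then $u=\phi b/z-e$ is meromorphic, has only a simple pole at $a$, and is square integrable away from $a$.

Center the family at $F(a)$. The sections $u\,\pi\chi$ are then locally Lipschitz, as in Lemma \ref{lem-pole}. For every compactly supported cutoff $\varphi$, stability gives
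\[4\int_\Sigma pqw\,\varphi^2|u|^2\le\int_\Sigma w\,|\db\varphi|^2|u|^2.\]
Letting $\varphi\to1$ with $\sup|\nabla\varphi|\to0$ gives $pq\equiv0$.

If $\Sigma$ were nonorientable, the same argument with the form $\hat Q$ of Section \ref{sec-non} would show that $\tilde\Sigma$ is a complex curve. This is impossible, since the complex orientation would descend to $\Sigma$.
\end{proof}

\subsection{Area and genus}
Our argument gives no upper bound for the area or the topology of a unit ball, so it leaves the following open.

\begin{question}
Does the Morse index bound the area and the genus of a closed minimal surface in $\CP^2$ that is not a complex curve?
\end{question}

\end{document}
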